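# Chow–Witt rings and Witt groups of all split flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove analogues of the theorems of Borel and Cartan for Witt-sheaf cohomology, in every Dynkin type and without inverting any prime. The cohomology of the Nisnevich classifying space of a split simply connected group is a polynomial ring. The total twisted cohomology of a split flag variety is a Koszul homology algebra, and it is free over the Witt ring. This determines the Chow–Witt rings and twisted Witt groups of all split flag varieties. It also shows that all torsion in the integral cohomology of split real flag manifolds has order two.

## 1. Results

Throughout, $k$ is a perfect field of characteristic $\ne2$, and $\mathbf W$ is the sheaf of Witt rings. Let $G$ be a split semisimple simply connected group of rank $\ell$, with maximal torus, Borel and parabolic subgroups $T\subset B\subset P$. Put $X=G/P$. Every flag variety of a split reductive group has this form.

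Let $L$ be the **derived** group of the Levi factor of $P$. It is simply connected, and we call it a *Levi group* of $G$. Let $K_G\supset K_L$ be maximal compact subgroups of $G(\mathbb R)\supset L(\mathbb R)$. They are connected. Put
$$r=\operatorname{rk}K_G,\qquad s=\operatorname{rk}K_L,$$
and let $d_1,\dots,d_r$ be the degrees of the generators of $H^*(BK_G;\mathbb Q)$. Let $BG=|G^\bullet|$ be the Nisnevich classifying space, and put $R_G=H^*(BG_{\mathbb R},\mathbf W)$.

**Theorem A.** We have $R_G=\mathbb Z[x_1,\dots,x_r]$ with $|x_i|=d_i$, and
$$H^*(BG_k,\mathbf W)\cong W(k)[x_1,\dots,x_r].$$
If $\tilde G$ is split reductive with derived group $G$, then $\bigoplus_{\chi\in X^*(\tilde G)/2}H^*(B\tilde G_k,\mathbf W(\chi))$ is the same ring.

For $\lambda\in\operatorname{Pic}X$ put $b_j(\lambda)=\dim H^j(X(\mathbb R);\mathbb Q(\lambda))$. Let $I_L\subset R_L$ be the ideal generated by the restrictions of the $x_i$.

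**Theorem B.** The ring $\mathcal H=\operatorname{Tor}^{R_G}(\mathbb Z,R_L)$, graded by total degree, is a free abelian group of finite rank $2^{r-s}\operatorname{rk}(R_L/I_L)$. There is an isomorphism of graded rings
$$\bigoplus_{\lambda\in\operatorname{Pic}(X)/2}H^*(X_k,\mathbf W(\lambda))\cong W(k)\otimes\mathcal H .$$
Each $H^j(X_k,\mathbf W(\lambda))$ is free over $W(k)$ of rank $b_j(\lambda)$.

**Theorem C.**

1. Let $Sq^2_\lambda=Sq^2+c_1(\lambda)$ act on $\mathrm{Ch}^*=CH^*(X)/2$. Compatibly with products,
$$\widetilde{CH}{}^j(X_k,\lambda)\cong H^j(X_k,\mathbf W(\lambda))\times_{H^j(\mathrm{Ch}^*,Sq^2_\lambda)}\{z\in CH^j(X):Sq^2_\lambda \bar z=0\}.$$
Additively this is $GW(k)^{b_j(\lambda)}\oplus\mathbb Z^{n_j-b_j(\lambda)}$, where $n_j=\operatorname{rk}CH^j(X)$.
2. Every torsion element of $H^*(X(\mathbb R);\mathbb Z(\lambda))$ is killed by $2$.

**Theorem D.** The Gersten–Witt spectral sequence of $(X_k,\lambda)$ degenerates at $E_2$. Hence Balmer's Witt group $W^i(X_k,\lambda)$ is free over $W(k)$ of rank $\sum_{j\equiv i\ (4)}b_j(\lambda)$.

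The proofs are explicit. For example, for $E_8/P_8$ the ring $\mathcal H$ has rank $16$. Its even part is
$$\mathbb Z[f_3,f_5,f_7]/(f_3f_5,\ f_5^2+f_3f_7,\ f_3^4-f_5f_7,\ f_7^2),\qquad |f_i|=2i,$$
and its odd part is the Poincaré dual module.

### Previous work

Theorem A was known for $Sp_{2n}$, $SL_n$, $GL_n$ and $SL_n^c$ [PW, An, HW, We, BW]. These groups are special, so their Nisnevich and étale classifying spaces agree. Étale classifying spaces of other groups are studied in [MMW]; we do not compute them.

Hudson, Matszangosz and Wendt [HMW] computed the Witt-sheaf cohomology and Chow–Witt rings in type $A$, and proved Theorem C(2) there. This extended work of Wendt, Matszangosz and Yang. They raised the question of Borel and Cartan formulas in other types [HMW, §1.2], and conjectured Theorem D in type $A$ [HMW, §1.3].

Liu and Liu [LL] recently reduced the additive computation of Chow–Witt groups, in all types, to the Smith forms of the real Bruhat boundary matrices. Lambert and Rabelo [LR] computed with these matrices in classical types of rank at most $7$ and in types $F_4,E_6,E_7$. Theorem C(2) determines the Smith forms in general.

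Over algebraically closed fields, untwisted Witt groups were known for full flags [KO, Ya, Zi], for classical types [He], and for many exceptional varieties [HZ]. Over general fields they were known for particular families, such as Grassmannians [BC], quadrics and spinor varieties.

### Method

We first prove freeness for minuscule and adjoint varieties. A splitting criterion then deduces Theorem A from these cases by computing one integral over $K_G$. Finally, we reduce every Levi group to one for which $I_L$ needs at most $s+1$ generators and has torsion-free quotient.

## 2. The Bruhat complex

The first lemma is the mechanism used for $BSL_n^c$ in [BW, §5.1].

**Lemma 2.1.** Let $Y'\to Y$ be a torsor under a split torus $T'$, with $Y$ smooth. Pullback and the tautological trivializations give a ring isomorphism
$$\bigoplus_{\chi\in X^*(T')/2}H^*(Y,\mathbf W(\chi))\cong H^*(Y',\mathbf W).$$

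*Proof.* It suffices to treat $\mathbb G_m$, allowing an additional twist. By Mayer–Vietoris we may assume that the torsor and the twist are trivial. The assertion is then the standard decomposition $H^*(Y\times\mathbb G_m,\mathbf W)=H^*(Y,\mathbf W)\oplus\langle t\rangle H^*(Y,\mathbf W)$. ∎

The variety $G/L$ is an affine bundle over a torsor on $X$ under the torus with character group $\operatorname{Pic}X$. Therefore
$$H^*(G/L,\mathbf W)=\bigoplus_{\lambda\in\operatorname{Pic}(X)/2}H^*(X,\mathbf W(\lambda)).\tag{2.1}$$
For $X=G/B$ only $\lambda=0$ contributes. Indeed, any other class has odd degree on the fibres of some $\mathbb P^1$-bundle $G/B\to G/P_\alpha$, and $H^*(Y\times\mathbb P^1,\mathbf W(\mathcal O(1)))=0$.

Let $\Omega_w$ be the Bruhat cells of $X$ over $\mathbb Z$, indexed by minimal coset representatives. Choose a generator $[w]$ of the line bundle $\det N_{\Omega_w/X}\otimes\lambda$. It is unique up to sign, and is a $T$-eigenvector of some weight $\chi_w$. For part (a) below, compare [LL].

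**Lemma 2.2.**

(a) There is a complex $\mathcal C(\lambda)$ of free abelian groups, with basis $[w]$ graded by codimension, such that $H^*(X_k,\mathbf W(\lambda))=H^*(\mathcal C(\lambda)\otimes W(k))$ for all $k$. Its matrix entries are $0$ or $\pm1$, and they vanish except at Bruhat covers.

(b) This complex is the direct sum of an acyclic complex and the subcomplex $\mathcal C_0$ spanned by the $[w]$ with $\chi_w\in2X^*(T)$.

(c) In $\mathcal C_0$, the entry at a cover $w=s_\alpha w'$ with $\alpha$ simple is zero.

*Proof.* Purity and homotopy invariance give a cellular complex over $W(k)$, whose entries are residues of the rank-one forms $[w]$.

Fix a cover $w'<w$ and a reduced word for $w$. Let $Y$ be the part of the Bott–Samelson resolution lying over $\Omega_w\cup\Omega_{w'}$. It is smooth over $\mathbb Z$. It consists of an open cell and a smooth divisor $D$, which map isomorphically to the two cells. Gersten complexes are compatible with proper pushforward [Fa], so we can compute the residue on $Y$.

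View $[w]$ as a rational section of $\omega_Y\otimes\omega_X^{-1}\otimes\lambda$. Its divisor is $nD$ for some $n$. Since $D$ is an affine space over $\mathbb Z$, its leading coefficient is $\pm[w']\otimes\nu^{-(n+1)}$, where $\nu$ generates $N_{D/Y}$. The residue is therefore $0$ for even $n$ and $\pm[w']$ for odd $n$. This proves (a). It also shows that a nonzero entry forces $\chi_w\equiv\chi_{w'}\pmod 2$. Thus $\mathcal C(\lambda)$ splits into summands $\mathcal C_\chi$ indexed by $\chi\in X^*(T)/2$.

If $w=s_\alpha w'$ with $\alpha$ simple, then $Y$ is a $P_\alpha$-orbit. Restricting to the $SL_2$-orbit $\mathbb P^1$ through $w$ and $w'$ gives
$$n\equiv\langle\chi_w,\alpha^\vee\rangle\equiv\langle\chi_{w'},\alpha^\vee\rangle\pmod2.$$
This proves (c).

For $\chi\ne0$, choose a simple $\alpha$ with $\langle\chi,\alpha^\vee\rangle$ odd, and filter $\mathcal C_\chi$ by $P_\alpha$-orbits. If an orbit is a single cell $\Omega_w$, then $SL_2$ fixes $w$, so $\langle\chi_w,\alpha^\vee\rangle=0$ and the cell does not occur. Every two-cell orbit that occurs contributes $\mathbb Z\xrightarrow{\pm1}\mathbb Z$. Hence $\mathcal C_\chi$ is acyclic. ∎

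**Lemma 2.3.** Let $G$ be simple, and let $P$ be the parabolic attached to a minuscule weight or to a dominant root. Then $H^*(\mathcal C(\lambda))$ is torsion-free for every $\lambda$.

*Proof.* Index the cells by the Weyl orbit of the given weight. The cell of $\beta$ has dimension $\#\{\gamma>0:\langle\beta,\gamma^\vee\rangle<0\}$.

In the minuscule case this equals a constant minus $\operatorname{ht}\beta$. So every cover is given by a simple reflection, and $\mathcal C_0$ has zero differential.

For a dominant short root $\theta$, the dimension is $\operatorname{ht}\theta-\operatorname{ht}\beta$ when $\beta>0$, and one less than that when $\beta<0$. So the only covers not given by simple reflections join $\alpha$ to $-\alpha'$, for adjacent simple roots $\alpha,\alpha'$. The same holds for long roots, by passing to the dual root system.

Thus $\mathcal C_0$ has at most one nonzero differential. Its support graph lies in the bipartite double cover of the Dynkin diagram, which is a forest. A forest has at most one perfect matching, so every minor is $0$ or $\pm1$. The cokernel is therefore torsion-free. ∎

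## 3. Witt cochains over the reals

In §§3–5 the base field is $\mathbb R$, so $W(\mathbb R)=\mathbb Z$. Write $C^*(Y)=R\Gamma(Y,\mathbf W)$, an $E_\infty$-algebra over $\mathbb Z$, and write $H^*(Y)$ for its cohomology. "Polynomial" means polynomial over $\mathbb Z$ on generators of even degree.

### Equivariant complexes

The varieties $G$ and $G/L$ are stratified by products of affine spaces and split tori, with trivial normal bundles. By localization, their cochain complexes are perfect and satisfy the Künneth formula against every smooth variety.

Put $N=\dim G/B=\dim K_G$. By §2, $C^*(G)\simeq C^*(G/B)$ is represented by a free complex in degrees $0,\dots,N$. It has one generator in each extreme degree, and $d^0=0$. Its dual $A_G$ is therefore a connective algebra with $H_0(A_G)=\mathbb Z$.

Consider the stable symmetric monoidal $\infty$-category
$$\operatorname{Rep}(G)=\lim_{\Delta}\operatorname{Mod}\bigl(C^*(G^\bullet)\bigr).$$
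By Künneth and Barr–Beck, its underlying category is that of $A_G$-modules. The forgetful functor to $D(\mathbb Z)$ is conservative and symmetric monoidal. Put $\Gamma_G=R\operatorname{Hom}(\mathbf 1,-)$, so that $\Gamma_G\mathbf 1=C^*(BG)$. Translation makes $C^*(G)$ a commutative algebra $\mathcal O$ in $\operatorname{Rep}(G)$, and
$$\Gamma_G\mathcal O=\mathbb Z,\qquad \Gamma_L\mathcal O=C^*(G/L).$$
The second equality holds because $G\to G/L$ is Zariski-locally trivial.

Since $A_G$ is connective with $H_0=\mathbb Z$, objects have Postnikov truncations, and the action on each cohomology group is trivial. In particular:

**(3.1)** *The lowest nonzero cohomology group of a bounded object $Q$ is also the lowest nonzero cohomology group of $\Gamma_GQ$.*

For $g\in R_G$ of positive even degree $d$, let $E(g)$ be the cone of $g:\mathbf 1[-d]\to\mathbf 1$. Its underlying complex is $\mathbb Z\oplus\mathbb Z[1-d]$. Put $E(g_1,\dots,g_n)=\bigotimes_iE(g_i)$. Suppose the $g_i$ vanish in $H^*\Gamma_G\mathcal A$ for a commutative algebra $\mathcal A$. Then the unit of $\mathcal A$ extends over each $E(g_i)$, and by multiplication over $E(g_1,\dots,g_n)$.

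**Lemma 3.1.** Suppose $R_L$ is polynomial and the unit extends to an equivalence $E(g_1,\dots,g_r)\simeq\mathcal O$ in $\operatorname{Rep}(L)$. Then $R_L$ is finite over $\mathbb Z[g_1,\dots,g_r]$. If $r\le s+1$, the kernel of $R_L\to H^*(G/L)$ is $(g_1,\dots,g_r)$.

*Proof.* For any object $M$, the quotient $(H^*\Gamma_LM)/g_i$ embeds in $H^*\Gamma_L(M\otimes E(g_i))$. Since $H^*(G/L)$ is finitely generated, induction and the graded Nakayama lemma give finiteness.

There is a finite spectral sequence from the Koszul homology $H_*(g;R_L)$ to $H^*\Gamma_LE(g)$. The ideal $(g)$ has grade $s$, so $H_j(g;R_L)=0$ for $j>r-s$. If $r\le s+1$, the spectral sequence degenerates. ∎

### Volumes

The signature is a natural multiplicative map $\operatorname{sgn}:C^*(Y)\to C^*(Y(\mathbb R);\mathbb Z)$. It is an equivalence after inverting $2$ [Ja]. The signature of $\langle t\rangle$ jumps by $2$ at $t=0$. Hence $\operatorname{sgn}$ sends a Thom class of rank $n$ to $\pm2^n$ times the topological Thom class.

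We identify $R_G[\frac12]$ with $H^*(BK_G;\mathbb Z[\frac12])$ by $2^{-n}\operatorname{sgn}$ in degree $n$. Euler classes then correspond to Euler classes, up to sign.

Since $H^N(K_G;\mathbb Q)\neq0$, the group $H^N(G)$ is infinite cyclic, generated by the point class $[\mathrm{pt}]$ of $G/B$. Let $\sigma$ and $\sigma_{\rm top}$ be the cohomology suspensions for $G$ and $K_G$. For homogeneous polynomial generators $f=(f_1,\dots,f_r)$ of $H^*(BK_G;\mathbb Q)$, define
$$\operatorname{vol}(f)=2^{r-\ell}\Bigl|\int_{K_G}\sigma_{\rm top}(f_1)\cdots\sigma_{\rm top}(f_r)\Bigr|.$$
A change of generators multiplies this by the absolute value of its determinant on indecomposables. We have
$$\sigma(f_1)\cdots\sigma(f_r)=\pm\operatorname{vol}(f)\,[\mathrm{pt}]\quad\text{in }H^N(G)\otimes\mathbb Q.\tag{3.2}$$
Indeed, $\sum d_i=N+r$, so the left side has signature $2^{N+r}\prod\sigma_{\rm top}(f_i)$. The covering $K_G\to(G/B)(\mathbb R)$ has degree $2^\ell$, so $\operatorname{sgn}[\mathrm{pt}]$ has integral $\pm2^{N+\ell}$.

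**Proposition 3.2.** $H^*(G)$ is torsion-free if and only if $R_G$ is polynomial. In that case, polynomial generators $x$ satisfy $E(x)\simeq\mathcal O$ and $\operatorname{vol}(x)=1$.

*Proof.* Suppose $H^*(G)$ is torsion-free. We follow Borel's classical argument. The Hopf algebra $H_*(A_G)$ embeds in $H_*(K_G;\mathbb Q)$. It is thus graded commutative, with Poincaré polynomial $\prod(1+t^{d_i-1})$.

Modulo a prime $p$, it is a tensor product of monogenic algebras by the Hopf–Borel theorem. For odd $p$ all factors are exterior, because the total dimension is $2^r$. For $p=2$, a factor $\mathbb F_2[y]/y^{2^h}$ contributes $\prod_{i<h}(1+t^{2^i|y|})$. The exponents in a product $\prod(1+t^{n_i})$ are uniquely determined, and here they are all odd. So again all factors are exterior.

It follows that the module of indecomposables is free of rank $r$, and that $H_*(A_G)$ is an exterior algebra on odd generators. The spectral sequence $\operatorname{Ext}_{H_*(A_G)}(\mathbb Z,\mathbb Z)\Rightarrow R_G$ begins with a polynomial ring in even total degrees. Hence $R_G$ is polynomial.

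Conversely, let $R_G=\mathbb Z[x]$. The map $E(x)\to\mathcal O$ becomes an equivalence after applying $\Gamma_G$, so it is an equivalence by (3.1). The products of distinct $\sigma(x_i)$ therefore form a basis of $H^*(G)$. Now apply (3.2). ∎

The following criterion is the main tool.

**Proposition 3.3.** Suppose $R_L$ is polynomial, $H^*(G/L)$ is torsion-free, and $r\le s+1$. Let $f_1,\dots,f_r$ be homogeneous generators of $H^*(BK_G;\mathbb Q)$, of degrees $d_i$. Suppose that $g_i\in R_L$, of degree $d_i$, and $m_i\in\mathbb Q^\times$ satisfy
$$f_i|_L\equiv m_ig_i\mod (g_1,\dots,g_{i-1})\,R_L\otimes\mathbb Q.$$
Assume that

1. $H^{d_i-1}(G/L)\otimes\mathbb Q=0$ for all $i$;
2. $\operatorname{vol}(f)=|m_1\cdots m_r|$.

Then $R_G$ is polynomial and $I_L=(g_1,\dots,g_r)$.

*Proof.* The $g_i$ vanish in $H^*(G/L)$ rationally, hence integrally. We obtain a map $\varphi:E=E(g)\to\mathcal O$ in $\operatorname{Rep}(L)$. On underlying cohomology it sends the standard basis to the products $y_J=\prod_{i\in J}y_i$ of certain classes $y_i\in H^{d_i-1}(G)$.

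The class $y_i$ is obtained by lifting $g_i$ to $H^{d_i-1}\Gamma_L(\mathcal O/\mathbf 1)$ and forgetting the action. By assumption 1, the lift is rationally unique. Each $f_j|_L$ has a lift coming from $\operatorname{Rep}(G)$, whose underlying class is $\sigma(f_j)$. Forgetting the action kills multiples of positive-degree elements of $R_L$. So, rationally, $y_i$ is $m_i^{-1}\sigma(f_i)$ plus a linear combination of earlier $\sigma(f_j)$. By assumption 2 and (3.2),
$$y_1\cdots y_r=\pm[\mathrm{pt}].$$

Truncation gives a map $\mathcal O\to\mathbf 1[-N]$ in $\operatorname{Rep}(L)$. Together with multiplication and $\varphi$, it gives maps
$$E\xrightarrow{\varphi}\mathcal O\longrightarrow E^\vee[-N].$$
The underlying pairing sends $(y_J,y_{J'})$ to $\pm1$ if $J$ and $J'$ are complementary, and to $0$ otherwise. The composite is therefore an equivalence, and $\mathcal O\simeq E\oplus Q$.

Both $E$ and $\mathcal O$ have cohomology of total rank $2^r$, so $Q$ has finite cohomology. If $Q\ne0$, then (3.1) gives nonzero torsion in the summand $H^*\Gamma_LQ$ of $H^*(G/L)$. This is impossible. Hence $\varphi$ is an equivalence and $H^*(G)$ is torsion-free.

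Proposition 3.2 shows that $R_G$ is polynomial. By Lemma 3.1, both $(g)$ and $I_L$ are the kernel of $R_L\to H^*(G/L)$. ∎

Assumption 1 is checked using Cartan's theorem, which identifies $H^*(K_G/K_L;\mathbb Q)$ with the rational Koszul homology of $g$. Its even part is $(R_L/(g))\otimes\mathbb Q$. Its odd part is zero if $r=s$, and is Poincaré dual to the even part if $r=s+1$.

**Lemma 3.4.** Let $G'\to G$ be a homomorphism with $R_G$ and $R_{G'}$ polynomial. Let $f_1,\dots,f_r$ be homogeneous generators of the $\mathbb Z[\frac12]$-algebra $R_G[\frac12]$, with $\operatorname{vol}(f)=1$. Suppose their restrictions lie in $R_{G'}$, and the monomials in $f$ of degree at most $\max d_i$ are linearly independent in $R_{G'}/2$. Then $R_G=\mathbb Z[f]$.

*Proof.* Write generators $x_i$ of $R_G$ as polynomials in $f$. A denominator in these polynomials would give a linear relation in $R_{G'}/2$, so the coefficients are integers. Since $\operatorname{vol}(x)=\operatorname{vol}(f)$, the matrix on indecomposables has determinant $\pm1$. ∎

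## 4. The ring $R_G$ is polynomial

By the Künneth formula we may assume that $G$ is simple. The *weight* of a class is half its degree.

### Types A and C

By [An, PW, HW], $R_{SL_n}$ is polynomial on the Pontryagin classes $p_i$ with $2i<n$, together with the Euler class if $n$ is even. The ring $R_{Sp_{2n}}$ is polynomial on the Borel classes $b_i$. Restriction to products of $SL_2$ identifies these classes, up to sign, with the usual generators for $SO(n)$ and the Chern classes for $U(n)$.

By Proposition 3.2, the product of the suspended usual generators has integral $\pm2^{\lfloor(n-1)/2\rfloor}$ over $SO(n)$. For $SU(n)$ and compact $Sp(n)$, the corresponding integral is classically $\pm1$.

### Types B and D

Let $G=\operatorname{Spin}(m,n)$ with $m\in\{n,n+1\}$. Then $K_G$ doubly covers $SO(m)\times SO(n)$.

For $L=SL_n$, the group $H^*(G/L)$ is torsion-free by Lemma 2.3. Since $K_G/K_L\cong\operatorname{Spin}(m)$, it has rank $2^{\lfloor m/2\rfloor}$. The Postnikov filtration of $A_L$ gives a spectral sequence
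$$H_*(G/L)\otimes H_*(L)\Rightarrow H_*(G)$$
for the homology of the dual complexes. Its initial term is free of rank $2^{\lfloor m/2\rfloor+\lfloor n/2\rfloor}=2^r$, which is the rank of the abutment. It therefore degenerates, and $R_G$ is polynomial.

Let $p^+,p^-$ be the total Pontryagin classes of $SO(m),SO(n)$. Let $e^\pm$ be their Euler classes, which are zero in odd rank. Put
$$\delta=(p^+-p^-)/4,\qquad z=(e^+-e^-)/2\quad(m\text{ even}).$$
We claim that
$$R_G=\mathbb Z\bigl[\,p_i^-\ (2i<n),\ \ \delta_i\ (2i<m),\ \ e^-\ (n\text{ even}),\ \ z\ (m\text{ even})\,\bigr].\tag{4.1}$$
The right side contains all $p_i^-$ and $\delta_i$, since $p^-_{n/2}=(e^-)^2$ and $\delta_{m/2}=z(z+e^-)$. Its generators have volume $2^v$, where
$$v=(r-n)+1+\lfloor\tfrac{m-1}2\rfloor+\lfloor\tfrac{n-1}2\rfloor-(m-1)=0.$$

Restrict to $SL_2^r$, formed from copies of $\operatorname{Spin}(2,2)$ and at most one $\operatorname{Spin}(2,1)$. In suitable integral coordinates, the Pontryagin roots of $p^-$ and $p^+$ are $v_i$ and $v_i+2\epsilon_i$. Here $v_i=0$ for the factor $\operatorname{Spin}(2,1)$. The proposed generators are therefore integral on $SL_2^r$, and
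$$\delta/p^-\equiv\sum_i\frac{\epsilon_i(v_i+\epsilon_i)}{1+v_i^2}\pmod 2.$$
Modulo $2$, the $v_i$ are algebraic over the field generated by the proposed generators. By Vandermonde, so are the $\epsilon_i(v_i+\epsilon_i)$, and hence the $\epsilon_i$. Thus the $r$ generators are algebraically independent modulo $2$. Lemma 3.4 proves (4.1).

### Type $G_2$

For $G/B$ and $\lambda=0$ we have $\chi_w=-\rho-w\rho$. The stabilizer of $\rho$ modulo $2$ has order $4$, so $\mathcal C_0$ has four generators. Since $H^*(SO(4);\mathbb Q)$ has dimension $4$, the differential of $\mathcal C_0$ vanishes. Proposition 3.2 applies.

### Type $F_4$

Here $K_G=(Sp(1)\times Sp(3))/\{\pm1\}$. Take $L=Sp_6$, which is covered by Lemma 2.3. Let $\epsilon_i$ be the Chern roots of $K_L=U(3)$.

The long roots of $G$ give $\operatorname{Spin}(4,4)$, whose maximal compact subgroup is locally $Sp(1)^4$. So the weights of the standard representations of $Sp(1)$ and $Sp(3)$ restrict to the eight weights $(\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3)/2$. Those of $Sp(1)$ are symmetric in the $\epsilon_i$, so they are $\pm b_1/2$.

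Take for $f$ the usual generators evaluated on doubled weights. Then $\operatorname{vol}(f)=2^{2+2+4+6}/2=2^{13}$. The first generator restricts to $b_1^2$ and the second to $3b_1^2-8b_2$. Modulo these,
$$\prod_i\bigl(t^2-(2\epsilon_i-b_1)^2\bigr)\equiv t^6+16b_1b_3t^2-64b_3^2 .$$
So we take
$$g=(b_1^2,\ b_2,\ b_1b_3,\ b_3^2),\qquad |m_1m_2m_3m_4|=8\cdot16\cdot64=2^{13}.\tag{4.2}$$
The quotient has basis $1,b_1,b_3$, and $\dim K_G/K_L=15$. The odd cohomology therefore lies in degrees $9,13,15$, whereas $d_i-1=3,3,7,11$. Proposition 3.3 applies.

### Type $E_7$

Here $K_G=SU(8)/\{\pm1\}$. For the Chern roots $w_i$ put $F(t)=\prod(t-2w_i)$. Define $f_i$, of weight $i$, by
$$F(t)=(t^4-2f_2t^2-8f_3t+f_2^2-4f_4)^2-64\bigl(f_5t^3+f_6t^2+(2f_7-f_2f_5)t+f_8\bigr).\tag{4.3}$$
Modulo decomposables, the coefficients of $F$ are
$$-4f_2,\ -16f_3,\ -8f_4,\ -64f_5,\ -64f_6,\ -128f_7,\ -64f_8.$$
Thus the $f_i$ generate $R_G[\frac12]$, and $\operatorname{vol}(f)=\frac12\cdot2^{35}/2^{34}=1$.

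Take $L=D_6$, which is covered by Lemma 2.3. By (4.1), $R_L=\mathbb Z[a,b,c,x,y,z]$, where
$$p_1^\pm=a\pm2x,\qquad p_2^\pm=b\pm2y,\qquad e^\pm=c\pm z.$$
The standard representation of $SU(8)$ restricts to $\mathfrak{so}(6)\oplus\mathfrak{so}(6)$ as a sum of two half-spin representations. For suitable orientations this gives
$$F|_L=\prod_\pm\bigl(t^4-2p_1^\pm t^2-8e^\pm t+(p_1^\pm)^2-4p_2^\pm\bigr).$$
The product equals
$$(t^4-2at^2-8ct+a^2+4x^2-4b)^2-16(xt^2+2zt+2y-ax)^2.$$
Comparing with (4.3), we find on $L$:
$$\begin{gathered}f_2=a,\qquad f_3=c,\qquad f_4=b+x^2,\qquad f_5=xz,\\ f_6=z^2+xy,\qquad f_7=yz+cx^2,\qquad f_8=y^2-axy+bx^2.\end{gathered}\tag{4.4}$$

The quotient by these elements is $\mathbb Z[x,y,z]/(xz,\ z^2+xy,\ yz,\ y^2-x^4)$. It is spanned by $1,x,x^2,x^3,x^4,z,y,xy$, so it vanishes above degree $16$. Since $\dim K_G/K_L=33$, there is no odd cohomology below degree $17$. All $d_i-1$ are at most $15$, so Proposition 3.3 applies with $g_i=f_i|_L$.

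Modulo $2$, the elements $f_2,\dots,f_6,x$ generate the fraction field of $R_L/2$, and
$$f_3x^6-f_7x^4+f_5f_6x^2-f_5^3=0.$$
So $f_2,\dots,f_7$ are algebraically independent modulo $2$. Among the monomials in $f$ of weight $8$, only $f_8$ involves $y^2$. Lemma 3.4 now gives
$$R_{E_7}=\mathbb Z[f_2,\dots,f_8].$$

### Type $E_6$

Here $K_G=Sp(4)/\{\pm1\}$. Apply (4.3) to the standard representation of $Sp(4)$. This defines generators $f_2,f_4,f_6,f_8$, of volume
$$2^{4-6}\cdot\tfrac12\cdot2^{20}/2^{17}=1.$$
Take $L=D_5$, a minuscule case with $r=s$. The standard representation restricts to the sum of the spin representations of $\mathfrak{so}(5)\oplus\mathfrak{so}(5)$. The restrictions of the $f_i$ are thus given by (4.4) with $c=z=0$. They lie in $R_L=\mathbb Z[a,b,x,y]$, and Proposition 3.3 applies.

### Type $E_8$

Here $K_G$ is doubly covered by $\operatorname{Spin}(16)$. Take $L=E_7$, which is covered by Lemma 2.3. The inclusion $\mathfrak{su}(8)\subset\mathfrak{so}(16)$ is the standard one.

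Use the Pontryagin and Euler classes evaluated on doubled weights. They have volume $2^{64}\cdot2^7=2^{71}$. Up to sign, they restrict to $F(0)$ and the coefficients of $t^{14},t^{12},\dots,t^2$ in $F(t)F(-t)$. Expand (4.3), reducing each row modulo the previous ones:

| class | $g_i$ | $\lvert m_i\rvert$ |
|---|---|---|
| coefficient of $t^{14}$ | $f_2$ | $2^3$ |
| coefficient of $t^{12}$ | $f_4$ | $2^4$ |
| coefficient of $t^{10}$ | $f_6+f_3^2$ | $2^7$ |
| $F(0)$ | $f_8$ | $2^6$ |
| coefficient of $t^8$ | $f_3f_5$ | $2^{11}$ |
| coefficient of $t^6$ | $f_5^2+f_3f_7$ | $2^{12}$ |
| coefficient of $t^4$ | $f_3^4-f_5f_7$ | $2^{14}$ |
| coefficient of $t^2$ | $f_7^2$ | $2^{14}$ |

For the last four rows, note that modulo the first four,
$$F(t)F(-t)\equiv(t^8+128f_3^2t^2)^2-(16f_3t^5+64f_5t^3+128f_7t)^2.$$
The product of the $|m_i|$ is $2^{71}$, as required.

The quotient is spanned by $1,f_3,f_3^2,f_3^3,f_3^4,f_5,f_7,f_3f_7$, so it vanishes above degree $24$. Since $\dim K_G/K_L=57$, there is no odd cohomology below degree $33$. All $d_i-1$ are at most $27$, so Proposition 3.3 applies.

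Hence $R_G$ is polynomial for every $G$.

## 5. Restriction to Levi groups

The ring $\mathcal H=\operatorname{Tor}^{R_G}(\mathbb Z,R_L)$ is the Koszul homology $H_*(x;R_L)$. By Lemma 3.1, $R_L/I_L$ is a finitely generated abelian group.

Call $L$ *good* if $\mathcal H$ is torsion-free of rank $2^{r-s}\operatorname{rk}(R_L/I_L)$ and is generated as a ring by $\operatorname{Tor}_0$ and $\operatorname{Tor}_1$.

**Lemma 5.1.** Each of the following conditions implies that $L$ is good.

(a) $I_L$ has $s+1$ homogeneous generators and $R_L/I_L$ is torsion-free.

(b) $I_L$ has $s$ homogeneous generators.

(c) $r\le s+1$ and $H^*(G/L)$ is torsion-free.

(d) $L$ contains a good Levi group $L_0$ with $\operatorname{rk}K_{L_0}=\operatorname{rk}K_L$.

*Proof.* (a) Let $g$ be the generators. Over any prime field, their Koszul homology lies in homological degrees $0$ and $1$ and has Euler characteristic zero. Its total dimension is therefore $2\operatorname{rk}(R_L/I_L)$, independently of the field. So $H_*(g;R_L)$ is torsion-free. The Koszul complex on the concatenation of $x$ and $g$ gives an isomorphism of algebras
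$$H_*(x;R_L)\otimes\textstyle\bigwedge(\mathbb Z^{s+1})\cong H_*(g;R_L)\otimes\bigwedge(\mathbb Z^{r}).$$
All three assertions follow.

(b) The generators form a regular sequence over every prime field. The quotient thus has constant dimension, so it is torsion-free. Apply (a).

(c) By Lemma 3.1, $R_L/I_L$ embeds in $H^*(G/L)$. Apply (a).

(d) The map $R_L\to R_{L_0}$ is a finite map of graded polynomial rings of equal dimension, so it is faithfully flat. Koszul homology commutes with this base change, and the three properties descend. ∎

**Proposition 5.2.** Every Levi group is good.

*Proof.* We may assume that $G$ is simple. Identities in the rings $R_L$ can be checked rationally.

**Classical types.** Up to a diagram automorphism, $L$ is a product of block groups $SL_{n_j}$, with $n_j\ge1$, and, outside type $A$, one smaller group of the same series. Let $V$ be the sum of the standard representations of the $SO(n_j)$, and put $h=\sum\lfloor n_j/2\rfloor$.

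In types $A,B,D$, if all $n_j$ are even then $r=s$, and (b) applies. Otherwise the Euler classes of $G$ restrict to zero.

In type $A$, the ideal $I_L$ is then generated by the $h=s$ positive-degree components of $p(V)$.

In types $B$ and $D$, let $\operatorname{Spin}(m',n')$ be the remaining factor, with classes $p'^-$ and $\delta'$. Then $p^-\mapsto p(V)p'^-$ and $\delta\mapsto p(V)\delta'$. Since $p(V)$ is invertible as a power series, the components of $p(V)\delta'$ generate the same ideal as those of $\delta'$. By (4.1), $I_L$ has $h+\lfloor n'/2\rfloor+\lfloor m'/2\rfloor=s$ generators.

In type $C$, let $Sp_{2m}$ be the remaining factor, with total Borel class $b'$. The total Borel class restricts to $c(V\otimes\mathbb C)\,b'$, and the first factor has only even weights. The odd-weight components generate the ideal of the $\lceil m/2\rceil$ odd-weight $b'_i$. There are $h+\lfloor m/2\rfloor$ components of positive even weight. Again $I_L$ has $s$ generators, and (b) applies.

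**Reduction in exceptional types.** The inclusions
$$A_1^{\lceil n/2\rceil}\subset A_n,\qquad D_{2n}\subset D_{2n+1},\qquad D_4\subset E_6$$
preserve the rank of the maximal compact subgroup. By (d), it suffices to treat Levi groups whose Weyl group contains $-1$, up to conjugacy. These correspond to the conjugacy classes of involutions in the Weyl group [Ri]. The cases $L=1$ and $L=G$ follow from (b).

**Types $G_2$ and $F_4$.** Lemma 2.3 and (c) cover both maximal Levi groups of $G_2$, and $B_3,C_3\subset F_4$. The remaining cases for $F_4$ lie in $C_3$, and we restrict (4.2).

On $C_2$ the ideal is $(b_1^2,b_2)$. On $A_1\tilde A_1$ the Chern roots are $\epsilon,\epsilon',-\epsilon'$, so the ideal is $(\epsilon^2,\epsilon'^2)$. On either factor it is principal. Apply (b).

**Type $E$.** The cases to consider are the members of the chain
$$E_7\supset D_6\supset D_4A_1\supset D_4$$
and the products of factors of $A_1^4\subset D_4A_1$, on Bourbaki's nodes $2,3,5,7$. This includes both classes of $A_1^3$ in $E_7$. For $E_6$, only $D_4$ and its subgroups occur. The pairs $E_7\subset E_8$ and $D_6\subset E_7$ are covered by (c).

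*The case $D_6\subset E_8$.* Substitute (4.4) into the table, and eliminate $a,b$ using $g_1,g_2$. Put $\pi=cz$. Then $g_3,\dots,g_7$ reduce successively to
$$c^2+z^2+xy,\qquad y^2-x^4,\qquad x\pi,\qquad y(\pi-x^3),\qquad x^6-\pi^2.$$
These imply $x^4y=0$ and $g_8=-x^5y=0$. So $I_L$ has $7=s+1$ generators.

Since $\mathbb Z[c,z]$ is free over $\mathbb Z[c^2+z^2,cz]$, the quotient $R_L/I_L$ is free over
$$\mathbb Z[x,y,\pi]/(y^2-x^4,\ x\pi,\ y\pi-x^3y,\ \pi^2-x^6).$$
These four relations, together with $x^4y$ and $x^7$, form a monic Gröbner basis for the lexicographic order $\pi>y>x$. The displayed ring therefore has the $\mathbb Z$-basis $1,x,\dots,x^6,\ y,xy,x^2y,x^3y,\ \pi$. Apply (a).

*The case $D_4A_1$.* We have $R_L=\mathbb Z[a_0,\xi_1,\xi_2,\xi_3,\epsilon]$. Here $\epsilon$ is the Euler class of $A_1$, and on $D_4$ we write $p_1^\pm=a_0\pm2\xi_1$ and $e^\pm=\xi_2\pm\xi_3$. Restriction from $D_6$ is given by
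$$\begin{gathered}a=a_0+\epsilon^2,\quad x=\xi_1,\quad c=\epsilon\xi_2,\quad z=\epsilon\xi_3,\\ b=\xi_2^2+\xi_3^2+\epsilon^2a_0,\quad y=\xi_2\xi_3+\epsilon^2\xi_1.\end{gathered}$$
Put $\Sigma_1=\sum\xi_i^2$, $\Sigma_2=\sum_{i<j}\xi_i^2\xi_j^2$ and $\Pi=\xi_1\xi_2\xi_3$. Then $(f_2,f_4)=(a_0+\epsilon^2,\ \Sigma_1-\epsilon^4)$. Modulo this ideal,
$$\begin{gathered}f_3=\epsilon\xi_2,\qquad f_5=\epsilon\xi_1\xi_3,\qquad f_6+f_3^2=\Pi+\epsilon^6,\\ f_7=(\xi_1^2+\xi_3^2)f_3+\epsilon^2f_5,\qquad f_8=\Sigma_2+2f_3f_5.\end{gathered}$$
Let $J=(a_0+\epsilon^2,\ \Sigma_1-\epsilon^4,\ \Pi+\epsilon^6,\ \Sigma_2)$.

For $G=E_8$, the elements $g_1,\dots,g_5$ generate $J+(\epsilon^2\Pi)$, which contains $\epsilon^8$. This ideal also contains $g_6$ and $g_7$, because modulo $(f_2,f_4)$,
$$g_6=\epsilon^2\Sigma_2+\epsilon^4\Pi,\qquad g_7=\epsilon^8\xi_2^2-\epsilon^4\Sigma_2-(\xi_1^2+\xi_3^2)\epsilon^2\Pi.$$
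The element $g_8$ was already redundant on $D_6$. So $I_L$ has $5=s$ generators.

For $G=E_7$ we get $I_L=J+\epsilon\,(\xi_2,\xi_1\xi_3)$, with $s+1$ generators. The generators of $J$, together with $\epsilon$, form a homogeneous system of parameters over every prime field. Hence $M=R_L/J$ is free over $\mathbb Z[\epsilon]$. It follows that $R_L/I_L$ is an extension of $M/\epsilon M$ by
$$M/(\xi_2,\xi_1\xi_3)=\mathbb Z[\epsilon,\xi_1,\xi_3]/(\xi_1\xi_3,\ \xi_1^2+\xi_3^2-\epsilon^4,\ \epsilon^6).$$
Both rings are cut out by systems of parameters over every prime field, so both are torsion-free. Apply (a).

*The case $D_4$.* Setting $\epsilon=0$ gives $I_L=(a_0,\Sigma_1,\Pi,\Sigma_2)$ for each of $E_6,E_7,E_8$. Apply (b).

*Products of $A_1$.* Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the Euler classes of $A_1^3\subset D_4$. Then $a_0=\sum\epsilon_i^2$, $\xi_i=\pm\epsilon_j\epsilon_k$ for $\{i,j,k\}=\{1,2,3\}$, and $\Pi=(\epsilon_1\epsilon_2\epsilon_3)^2$. Let $q_i$ be the elementary symmetric functions in $\epsilon^2,\epsilon_1^2,\epsilon_2^2,\epsilon_3^2$. On $A_1^4$, the ideal is
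$$(q_1,q_2,q_3,q_4)\ \text{ for }E_8,\qquad (q_1,q_2,q_3,\epsilon\epsilon_1\epsilon_3)\ \text{ for }E_7.$$
The ideal for $E_6$ is obtained by putting $\epsilon=0$.

Now set some variables equal to zero. This leaves as many nonzero generators as variables, except for $E_7$ when only $\epsilon_2$ vanishes. In that case $q_3=(\epsilon\epsilon_1\epsilon_3)^2$ is redundant. So (b) applies in all cases. ∎

**Corollary 5.3.** $H^*(G/L)\cong\mathcal H$ as graded rings. In particular, $H^*(\mathcal C(\lambda))$ is free for all $P$ and $\lambda$.

*Proof.* Since $\mathcal O\simeq E(x)$ is built from finitely many shifts of the unit,
$$C^*(G/L)\simeq C^*(BL)\otimes_{C^*(BG)}\mathbb Z.$$
The multiplicative Künneth spectral sequence has $E^2=\mathcal H$. Rationally, the diagram of cochain algebras is formal, because their cohomology rings are polynomial. So the rational spectral sequence degenerates and splits multiplicatively; this is Cartan's theorem. Since $\mathcal H$ is torsion-free, the integral spectral sequence degenerates too, and $H^*(G/L)$ is free.

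The bottom filtration step is $A=R_L/I_L$, which lies in even degrees. The odd part of the next step is canonically $\operatorname{Tor}_1$. By goodness, the exterior algebra $\bigwedge_A\operatorname{Tor}_1$ surjects onto both $\mathcal H$ and $H^*(G/L)$. The two kernels agree rationally and both quotients are torsion-free, so the kernels are equal. The last assertion follows from (2.1). ∎

## 6. Proofs of Theorems A, B and C

Let $S=\operatorname{Spec}\mathbb Z[\frac12]$ and
$$\Lambda=W(\mathbb Z[\tfrac12])=\mathbb Z[\gamma]/(2\gamma,\gamma^2)\subset W(\mathbb Q),\qquad\gamma=\langle2\rangle-1.$$
The residue sequence gives $H^*(S,\mathbf W)=\Lambda$, and $\Lambda/\gamma=W(\mathbb R)$. By [Ba, Theorem 1.1], Witt-sheaf cohomology over $S$ is represented by a motivic ring spectrum that is stable under base change to fields.

*Proof of Theorem A.* The Bruhat stratifications of the powers $G^n$ represent $C^*(BG_S)$ by a complex of finitely generated free $\Lambda$-modules in nonnegative degrees. Tensoring it termwise with $W(k)$ gives $C^*(BG_k)$.

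Modulo $\gamma$, its cohomology is $R_G$, which is free and even. Since $\gamma$ is nilpotent, matrix entries that are units modulo $\gamma$ are units. Cancelling them leaves a complex concentrated in even degrees. Thus $H^*(BG_S,\mathbf W)$ is free and commutes with base change.

Lifts of the $x_i$ define a map $\Lambda[x]\to H^*(BG_S,\mathbf W)$. It is an isomorphism modulo $\gamma$, hence an isomorphism. For $\tilde G$, apply Lemma 2.1 levelwise to the torsor $BG\simeq|(\tilde G/G)\times\tilde G^\bullet|\to B\tilde G$. ∎

*Proof of Theorem B.* By Corollary 5.3, $\mathcal H=\bigoplus_\lambda H^*(\mathcal C(\lambda))$ is free. Lemma 2.2 gives the additive statement over $k$. The signature comparison identifies the ranks with $b_j(\lambda)$.

Since $\Lambda\subset W(\mathbb Q)$, the cellular complex over $S$ is $\mathcal C(\lambda)\otimes\Lambda$. It remains to show that $\mathcal H\subset\mathcal H\otimes\Lambda$ is closed under the product over $S$. By Poincaré duality over $\mathbb R$, the intersection pairing on $\mathcal H$ is unimodular. It therefore suffices to show that
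$$\deg(uvw)\in\mathbb Z\subset\Lambda$$
for integral cellular cycles $u,v,w$ of total degree $\dim X$ and total twist $\omega_X$ modulo squares.

Let $O$ be the local ring of $(G\times G)_{\mathbb Z}$ at the generic point of the fibre over $2$. It is a discrete valuation ring with uniformizer $2$. Let $k'$ be its fraction field, and let $h_1,h_2\in G(O)$ be the tautological points. The group $G(k')$ is generated by root subgroups, so it acts trivially on cohomology. We may thus compute $\deg(u\cdot h_1v\cdot h_2w)$ in $W(k')$.

For three cells occurring in $u,v,w$, put $Z=\Omega\cap h_1\Omega'\cap h_2\Omega''\subset X_O$. Kleiman's dimension theorem applies on both fibres. It shows that $Z$ has finite fibres and equals the intersection of the three closures. Hence $Z$ is a finite flat local complete intersection over $O$. On the generic fibre, which has characteristic zero, the intersection is transversal.

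The integral generators of the three cells identify $\omega_{Z/O}$ with the square of a line bundle $\mathcal M$. Grothendieck duality gives a unimodular symmetric form on $H^0(Z,\mathcal M)$. Over $k'$, this is up to sign the trace form that the three cells contribute to the degree.

Consequently the discriminant of $\deg(uvw)$ has even valuation. For an integer $n$, the discriminant of $n+\gamma$ has odd valuation. So $\deg(uvw)\in\mathbb Z$. ∎

*Proof of Theorem C.* Write $\mathcal C=\mathcal C(\lambda)$. The cellular complex for $\mathbf I^j(\lambda)$ is the subcomplex of $\mathcal C\otimes W(k)$ with terms $\mathcal C^i\otimes I(k)^{j-i}$. The complex $\mathcal C/2$ is $(\mathrm{Ch}^*,Sq^2_\lambda)$, by the identification of the Bockstein due to Totaro and Asok–Fasel; see [HMW, §3.1].

Since $H^*(\mathcal C)$ is free, $\mathcal C$ is a direct sum of its cohomology and complexes $\mathbb Z\xrightarrow{1}\mathbb Z$. Let $\mathcal B^j\subset\mathcal C^j$ be the boundaries. Then
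$$H^j(X_k,\mathbf I^j(\lambda))\cong\bigl(H^j(\mathcal C)\otimes W(k)\bigr)\oplus\mathcal B^j/2.\tag{6.1}$$
The natural maps identify this group with
$$H^j(X_k,\mathbf W(\lambda))\times_{H^j(\mathcal C/2)}\ker Sq^2_\lambda.$$
The same splitting shows that the Bockstein $\partial_\lambda:CH^j(X)\to H^{j+1}(X,\mathbf I^{j+1}(\lambda))$ has kernel $\{z:Sq^2_\lambda\bar z=0\}$.

Since $CH^*(X)$ is torsion-free, [HW, Proposition 2.11] gives, compatibly with products,
$$\widetilde{CH}{}^j(X,\lambda)=H^j(X,\mathbf I^j(\lambda))\times_{\mathrm{Ch}^j}\ker\partial_\lambda.$$
This proves the formula in (1). The additive description follows from $GW(k)=W(k)\times_{\mathbb Z/2}\mathbb Z$.

For cellular varieties, the real cycle class map $H^j(X_{\mathbb R},\mathbf I^j(\lambda))\to H^j(X(\mathbb R);\mathbb Z(\lambda))$ is an isomorphism [HWXZ, Theorem 5.7]. So (2) follows from (6.1). ∎

## 7. Proof of Theorem D

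Write $\mathbb L(A)$ for $4$-periodic symmetric L-theory. We use the following known results.

1. Inverting $\eta$ in hermitian K-theory gives a motivic $E_\infty$-ring $KW$ over $\mathbb Z$ that is stable under base change and absolutely pure [CHN]. On regular schemes it represents $\mathbb L$, hence Balmer's Witt theory when $2$ is invertible. Purity gives a cofibre sequence of $\mathbb L(\mathbb Z)$-modules
$$\mathbb L(\mathbb Z)\to\mathbb L(\mathbb Z[\tfrac12])\xrightarrow{\partial}\mathbb L(\mathbb F_2).$$
2. The natural ring map $\mathbb L(A)\to K(A)^{tC_2}\xrightarrow{\rm rank}\mathbb Z^{tC_2}$ is an equivalence for $A=\mathbb F_2$. This follows from [C+, §3.1] and Quillen's computation of $K_*(\mathbb F_2)$. Consequently $\mathbb L(\mathbb Z)\to\mathbb L(\mathbb F_2)$ factors through a ring map $\mathbb L(\mathbb R)\to\mathbb L(\mathbb F_2)$.
3. We have $\pi_0\mathbb L(\mathbb Z)=\mathbb Z$. For $A=\mathbb Z[\frac12]$ or $A=k$, the group $\pi_n\mathbb L(A)$ is $W(A)$ if $4\mid n$, and zero otherwise.
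4. Over $\mathbb R$, the Gersten–Witt spectral sequence degenerates rationally [ALP].

Let $\mathcal N$ be the $\lambda$-twisted $KW$-cohomology spectrum of $X_{\mathbb Z}$. The Bruhat cells filter this $\mathbb L(\mathbb Z)$-module, with one copy of $\Sigma^{-j}\mathbb L(\mathbb Z)$ for each cell of codimension $j$. Base change to $\mathbb L(k)$ gives the corresponding filtered spectrum for $X_k$, as one checks on graded pieces.

Taking $k=\mathbb R$ identifies the first differential with that of $\mathcal C=\mathcal C(\lambda)$. Since $H^*(\mathcal C)$ is free, every $\mathbb L(\mathbb Z)$-module $M$ gives a spectral sequence
$$E_2(M)=H^*(\mathcal C)\otimes\pi_*M\Longrightarrow\pi_*(\mathcal N\otimes_{\mathbb L(\mathbb Z)}M).$$
Degeneration passes from an $\mathbb L(\mathbb Z)$-algebra $M$ to every $M$-algebra $M'$, because $E_2(M')$ is generated over $\pi_*M'$ by the image of $E_2(M)$.

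For $M=\mathbb L(\mathbb R)$, the $E_2$-page is torsion-free, so the spectral sequence degenerates by (4). By (2), it degenerates for $\mathbb L(\mathbb F_2)$.

By (1) and (3), the module map
$$(\text{base change},\partial):\mathbb L(\mathbb Z[\tfrac12])\to\mathbb L(\mathbb R)\times\mathbb L(\mathbb F_2)$$
is injective on homotopy groups. It is therefore injective on $E_2$-pages. So the spectral sequence degenerates for $\mathbb L(\mathbb Z[\frac12])$, and hence for $\mathbb L(k)$.

Finally, the cell filtration of $X_k$ maps to the coniveau filtration. On $E_2$-pages this induces the isomorphism of Lemma 2.2(a). Thus the Gersten–Witt spectral sequence degenerates. Its terms are free $W(k)$-modules by Theorem B, so all extensions split. ∎
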